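\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\tr{\operatorname{tr}}

\title{Embedded Willmore surfaces of fixed genus and large energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $g\geq2$ we construct infinitely many closed Willmore surfaces of genus $g$ embedded in $\R^3$, no two of which are M\"obius equivalent. Their energies tend to infinity, their conformal classes degenerate, and none of them is minimal in a space form. They are obtained by gluing $g$ of Pinkall's Hopf tori at almost umbilic points. The construction involves small divisors, which we control by counting integer points near the dispersion curve of a Lam\'e operator.
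\end{abstract}
\maketitle

\section{Introduction}
Let $f:\Sigma\to\R^3$ be an immersion of a closed surface, with second fundamental form $A$, mean curvature $H=\tr A$ and tracefree part $A^\circ$. It is called Willmore if it is a critical point of
$$W(f)=\frac14\int H^2d\mu=\frac12\int|A^\circ|^2d\mu+2\pi\chi(\Sigma),$$
that is, if
\begin{equation}\label{Willmore}
\Delta H+|A^\circ|^2H=0.
\end{equation}
Since $|A^\circ|^2d\mu$ is conformally invariant, we can move freely between $\R^3$, $S^3$ and $\R\times S^2$.

An embedded Willmore sphere is round \cite{Br}. Y. Li \cite{Li} proved that embedded Willmore surfaces of a fixed genus are compact modulo M\"obius transformations, provided that their energies are bounded and their conformal classes stay in a compact set. For embedded minimal surfaces in $S^3$, neither assumption is needed \cite{CS}. Pinkall \cite{Pin} found embedded Willmore tori with unbounded energy, by means of a circle action. No such action exists in higher genus. We will show that compactness fails there as well.

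\begin{thm}\label{main1}
For every $g\geq2$ there is a sequence $\Sigma_k$ of closed Willmore surfaces of genus $g$, embedded in $\R^3$, such that
\begin{itemize}
\item[1)] $W(\Sigma_k)\to+\infty$;
\item[2)] the conformal class of $\Sigma_k$ leaves every compact subset of the moduli space;
\item[3)] no open piece of $\Sigma_k$ is minimal for a conformal metric of constant curvature.
\end{itemize}
For large $\Lambda$, there are at least $c_g\sqrt\Lambda$ M\"obius classes of such surfaces with $W\leq\Lambda$, where $c_g>0$.
\end{thm}

\begin{rem}
The embedded Willmore surfaces of genus $g\geq2$ that we know from the literature are minimal surfaces in $S^3$, such as those of Lawson \cite{La}, and energy minimizers \cite{S,BK}. Their energy is bounded in terms of $g$. L. Heller and S. Heller \cite{HH} recently proved that the minimizers of large genus are Lawson surfaces. They also announced Willmore surfaces with property 3) in every sufficiently large genus; these have self-intersections. Further Willmore tori are constructed in \cite{FP,BB}.
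\end{rem}

Pinkall's torus $P_n$ is the preimage, under the Hopf map, of an elastic curve which oscillates $n$ times around the equator of $S^2$. Its energy is
\begin{equation}\label{WP}
W(P_n)=d_0^2n^2+O(1),\qquad d_0=8\pi^{3/2}/\Gamma(1/4)^2.
\end{equation}
Theorem \ref{main1} comes from the following gluing theorem.

\begin{thm}\label{main2}
There is a set $\mathcal N\subset\mathbb N$ of positive lower density with the following property. For every $g\geq2$ and every sufficiently large $n\in\mathcal N$, a connected sum of $g$ M\"obius images of $P_n$ can be perturbed to an embedded Willmore surface $\Sigma_{g,n}$, with
$$W(\Sigma_{g,n})=g\,W(P_n)-4\pi(g-1)+O(n^{-3}).$$
\end{thm}

\begin{rem}
Our surfaces violate both assumptions of Li's theorem at once. They do not decide whether, for $g\geq2$, one of the two assumptions alone gives compactness. For degenerating sequences with bounded energy, see \cite{LR,LYZ}.
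\end{rem}

We start from the connected sum of Bauer and Kuwert \cite{BK}. At non-umbilic points, a neck of radius $\rho$ changes the energy by a multiple of $\rho^2$, and this prevents the surface from being critical. But when $P_n$ is scaled so that its oscillations have unit size, it has points where $|A^\circ|$ is of order $1/n$ and $|\nabla A^\circ|$ is of order one. There the Bauer--Kuwert term is balanced by the next term, with $\rho$ of order $1/n$.

The main difficulty is to invert the linearization $J$ of \eqref{Willmore} on $P_n$. We need the following lemma, in the quantitative form given by Lemma \ref{inverse}.

\begin{lem}\label{nondeg}
For $n$ in a set $\mathcal N$ of positive lower density, every solution of $Jw=0$ on $P_n$ is the normal part of a conformal Killing field.
\end{lem}

The operator $J$ has travelling waves, which may almost close up on the torus. To avoid this we will prove an arithmetic statement.

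\begin{lem}\label{arith}
Let $\omega(x,\epsilon)$ be real analytic near $[0,3]\times\{0\}$ and odd in $x$. Assume that $\omega_0=\omega(\cdot,0)$ satisfies
\begin{itemize}
\item[1)] $\omega_0(x)=cx^3+O(x^5)$ with $c>0$, and $\omega_0''>0$ on $(0,3]$;
\item[2)] there is no $x\in(0,2]$ for which $x$, $\omega_0(x)$, $\omega_0'(x)$ are all rational;
\item[3)] $\omega_0(1)$ and $\omega_0(2)$ are not integers.
\end{itemize}
Then, for some $C$ and all $n$ in a set of positive lower density,
\begin{equation}\label{sum}
\sum_{l=0}^{2n}\ \sum_{m\in\Z\setminus\{0\}}\big|m-n\,\omega(l/n,n^{-2})\big|^{-2}\leq Cn^{11/4}.
\end{equation}
\end{lem}

Its proof is in the appendix. We write $a\lesssim b$ for $a\leq Cb$, and $a\asymp b$ when also $b\lesssim a$. Constants may depend on $g$, but not on $n$.

\section{The Jacobi operator of Pinkall's tori}
In this section we describe $P_n$, study the Floquet multipliers of $J$, and deduce Lemma \ref{nondeg} from Lemma \ref{arith}.

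\subsection{The tori}
We follow \cite{Pin,LS}, but work in the sphere of radius $1/\delta$. Use the coordinates
\begin{equation}\label{coord}
(X,Y,Z)\mapsto\delta^{-1}\big(\cos(\tfrac\pi4-\delta Z)e^{i\delta(Y+X)},\ \sin(\tfrac\pi4-\delta Z)e^{i\delta(Y-X)}\big),
\end{equation}
in which the metric is $dX^2+dY^2+2\sin(2\delta Z)\,dXdY+dZ^2$. The Hopf field is $\partial_Y$, and $\{Z=0\}$ is a Clifford torus. Let
$$\kappa''+\tfrac12\kappa^3+2\delta^2\kappa=0,\qquad\kappa(0)=0,\quad\kappa'(0)=1.$$
Then $\kappa'^2=1-\frac14\kappa^4-2\delta^2\kappa^2$, and $\kappa(s+\ell/2)=-\kappa(s)$, where $\ell$ is the period. With $b=\sqrt{1+4\delta^4}$, define a curve through the origin by
$$\sin2\delta Z=\frac{2\delta\kappa}{b},\qquad X'=\frac{\kappa^2-4\delta^2}{2b\cos^22\delta Z},\qquad Y'=-X'\sin2\delta Z.$$
It is horizontal and has unit speed, and its Hopf projection has geodesic curvature $\kappa$. Hence
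$$f_0(s,y)=(X(s),Y(s)+y,Z(s))$$
has metric $ds^2+dy^2$. Reversing the coordinate $y$ if necessary, its second fundamental form is
$A=\left(\begin{smallmatrix}\kappa&\delta\\ \delta&0\end{smallmatrix}\right)$. So $f_0$ solves \eqref{Willmore}.

We have $f_0(s+\ell,y)=f_0(s,y)+(d,0,0)$, where $\ell$ and $d$ are analytic in $\delta^2$. At $\delta=0$ the curve is Euler's rectangular elastica, for which
$$\ell_0=\Gamma(1/4)^2/\sqrt\pi,\qquad d_0=\tfrac12\int_0^{\ell_0}\kappa^2ds=8\pi/\ell_0.$$
For large $n$, define $\delta=\delta_n$ by $\delta d=\pi/n$. Then $n\delta_n$ is an analytic function of $n^{-2}$, and $f_0$ closes up with periods $(n\ell,\pi/\delta)$ and $(0,2\pi/\delta)$. This torus is $P_n$. Its area is comparable to $n^2$, and integrating $\kappa^2/4+\delta^2$ gives \eqref{WP}. The maps $f_0:\R^2\to\R^3$ are uniformly bi-Lipschitz, so $P_n$ is embedded. It is invariant under the half-turn
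$$\iota(X,Y,Z)=(-X,Y,-Z),$$
which acts by $(s,y)\mapsto(-s,y)$.

Let $N$ be the unit normal, and $\nu=\langle N,\cdot\rangle=(\nu_1,0,\nu_3)$. The functions $\nu_1,\nu_3$ are even in $s$ and in $\delta$. At $\delta=0$ they are $\kappa'$ and $\kappa^2/2$, up to sign. Every conformal Killing field $\xi$ of the sphere satisfies
\begin{equation}\label{Killing}
\|\nu\cdot\xi\|_{L^2(P_n)}\gtrsim n\inf_{t\in\R}\,\sup|\xi-t\partial_Y|.
\end{equation}
Indeed, $\nu_1$ and $\nu_3$ are independent over a period, while $\xi$ varies there by $O(\delta\sup|\xi|)$. Moreover, a conformal Killing field which is parallel to $\partial_Y$ along the Clifford torus is a constant multiple of $\partial_Y$.

Any function on $P_n$ has an orthogonal decomposition
$$w=\sum_ke_kw_k(s),\qquad e_k=\exp\Big(\frac{i\pi ls}{n\ell}+i\delta jy\Big).$$
Here $w_k$ is $\ell$-periodic, and the \emph{modes} $k=(l,j)$ satisfy $-n<l\leq n$, with $l+j$ even. We put
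$$x=l/n,\qquad\eta=\delta j,\qquad\varrho=\varrho_k=(1+|l|+|j|)/n.$$
By \eqref{coord} and \eqref{Killing}, the conformal Killing fields give a nonzero solution of $Jw=0$ in each of the nine modes
\begin{equation}\label{nine}
(0,0),\quad(\pm1,\pm1),\quad(\pm2,0),\quad(0,\pm2).
\end{equation}

\subsection{The Floquet multipliers}
Under the variation $wN$ we have
\begin{gather*}
\dot H=\Delta w+(|A|^2+2\delta^2)w,\\
(|A|^2)^\cdot=2\langle A,\nabla^2w\rangle+2w\tr A^3+2\delta^2Hw,\\
\dot\Delta\phi=2w\langle A,\nabla^2\phi\rangle+2A(\nabla w,\nabla\phi)+w\nabla H\cdot\nabla\phi-H\nabla w\cdot\nabla\phi.
\end{gather*}
Therefore the linearization of \eqref{Willmore} is the self-adjoint operator
\begin{align*}
Jw={}&\Delta^2w+6\delta^2\Delta w+\tfrac52(\kappa^2w_s)_s+\tfrac12\kappa^2w_{yy}\\
&+(3\kappa'^2-\tfrac12\kappa^4+8\delta^4)w+\delta Bw_y,\qquad B=4\kappa\partial_s+2\kappa'.
\end{align*}
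We compare it with the Lam\'e operator
$$L=\Delta+|A^\circ|^2=\Delta+\tfrac12\kappa^2+2\delta^2.$$
Replace $\partial_y$ by $i\eta$, and write $J=J_0+i\delta\eta B$. If $Lv=0$, then the equations for $v$ and $\kappa$ give
$$J_0(\kappa v)=-2\delta^2Bv',\qquad J_0v'=\tfrac12\eta^2B(\kappa v).$$
It follows that
\begin{equation}\label{intertwine}
Lv=0\quad\Longrightarrow\quad J(i\eta\kappa v+2\delta v')=0.
\end{equation}

Let $\mathcal M$ be the monodromy of $J$ over $[0,\ell]$, and $M$ that of $L$ over $[0,\ell/2]$. Both have determinant one and are analytic in $(\eta,\delta)$. The map \eqref{intertwine} is injective when $\eta\neq0$ and $\delta$ is small. So the characteristic polynomial of $M^2$ divides that of $\mathcal M$ for these parameters, and by analyticity for all parameters. With $\mu=e^{i\pi x}$, this means
\begin{equation}\label{factor}
\mu^{-2}\det(\mu-\mathcal M)=-E(x,\eta)\,E(2-x,\eta)\,\big(2\cos\pi x-\Theta(\eta,\delta)\big),
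\end{equation}
where $E(x,\eta)=\tr M+2\cos(\pi x/2)$ and $\Theta$ is analytic.

We claim that
\begin{equation}\label{hyperbolic}
\Theta(\eta,0)>2\qquad\text{for real }\eta\neq0.
\end{equation}
At $\delta=0$ one has $\kappa J=L\tilde L$, where
$$\tilde Lw=\kappa w''-2\kappa'w'+(\tfrac12\kappa^3-\eta^2\kappa)w.$$
Since $\tilde L(\kappa v)=-2v$ for $v\in\ker L$, we get $\ker J=\kappa\ker L\oplus\ker\tilde L$. Substitution shows that $\tilde L$ annihilates
$$(\kappa'-\eta\kappa)\exp\Big(\eta\int_0^s\frac{p-\kappa^2/2}{p+\kappa^2/2}\Big),\qquad p=\eta^2+\sqrt{1+\eta^4}.$$
The integrand is positive because $\kappa^2\leq2$. This proves \eqref{hyperbolic}.

\begin{lem}\label{band}
There is an analytic function $\varphi(x,\epsilon)$ such that $\omega=x-\varphi$ satisfies the assumptions of Lemma \ref{arith}, and such that, for fixed $\eta_0$ and large $n$,
\begin{equation}\label{Esize}
|E(x,\eta)|\asymp\big|(j/n)^2-\varphi(x,n^{-2})^2\big|,\qquad\varphi(x,n^{-2})\asymp x,
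\end{equation}
whenever $0\leq x\leq2$ and $|\eta|\leq\eta_0$. Moreover,
\begin{equation}\label{cubic}
n\,\omega(l/n,n^{-2})\asymp l^3/n^2\qquad(2\leq l\leq2n).
\end{equation}
\end{lem}

\begin{proof}
For $\eta=0$, the function $\kappa$ solves $L\kappa=0$. It is $\ell/2$-antiperiodic, with one zero in each half period. At $\delta=0$ the other such eigenfunction is $\pm\sqrt{1-\kappa^2/2}$, with $\eta^2=-1/2$. By the theory of Hill's equation \cite{MW}, $\tr M$ equals $-2$ at $\eta=0$ and has positive derivative in $\eta^2$ for $\eta^2\geq0$. So $E=0$ defines $\eta^2$ as an analytic function of $\sin^2(\pi x/4)$ and $\delta^2$, with a simple zero where $\sin^2(\pi x/4)=0$. Write it as $(\pi\varphi/d)^2$, with $\varphi$ odd in $x$ and positive on $(0,4)$. This gives \eqref{Esize}.

At $\delta=0$ the Floquet solutions of $L$ are
$$\sqrt G\,\exp\Big(\pm i\eta\sqrt{\tfrac14-\eta^4}\int\frac{ds}G\Big),\qquad G=\eta^2+\tfrac14\kappa^2.$$
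The usual formula for the derivative of the Floquet exponent gives $\pi\,dx/d\eta=(\frac14-\eta^4)^{-1/2}\int_0^{\ell_0}G\,ds$. For $\varphi_0=\varphi(\cdot,0)$ it reads
\begin{equation}\label{ODE}
\varphi_0'^2\Big(1+\frac{\ell_0^4\varphi_0^2}{256\pi}\Big)^2=1-\frac{\ell_0^4\varphi_0^4}{1024}.
\end{equation}
Thus $\varphi_0=x-cx^3+O(x^5)$ with $c>0$, and $\varphi_0''<0$ on $(0,4)$. On this interval, $0<\varphi_0\leq\sqrt{32}/\ell_0<1$. So assumptions 1) and 3) hold. By Chudnovsky's theorem \cite{Ch}, $\pi$ and $\Gamma(1/4)$ are algebraically independent, and hence so are $\pi$ and $\ell_0$. Then \eqref{ODE} cannot hold with $\varphi_0\neq0$ and $\varphi_0'$ both rational. This gives 2).

The components of the conformal Gauss map solve $Lv=0$ \cite{Br}, and one of them is a nonzero function in the mode $(1,1)$. Hence $\omega(1/n,n^{-2})=0$ for all large $n$. Being odd and analytic, $\omega$ is divisible by $x(x^2-\epsilon)$. The quotient is positive on $[0,2]$ by 1), and \eqref{cubic} follows.
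\end{proof}

From now on, $\mathcal N$ consists of the large $n$ which satisfy \eqref{sum} for this $\omega$.

\subsection{The proof of Lemma \ref{nondeg}}
Slowly varying translations of $P_n$ cost very little energy. We therefore represent them as translations, rather than as normal graphs.

Fix a small $\varrho_0>0$, and call $k$ \emph{slow} if $\varrho_k\leq\varrho_0$. For slow $k$ write $w_k=\nu\cdot a_k+w_k^\perp$, where $a_k\in\C\times\{0\}\times\C$, and $w_k^\perp$ is orthogonal to $\nu_1,\nu_3$ on $[0,\ell]$. Put
$$\mathcal Rw=h+(w-\nu\cdot h)N,\qquad h=\sum_{k\ \mathrm{slow}}e_ka_k.$$
Then $\mathcal R$ is uniformly bounded on $L^2$, and $\nu\cdot\mathcal Rw=w$. Its adjoint satisfies $\mathcal R^*(e\nu)=e$ for every function $e$.

For a vector field $U$ and a covector field $F$ along $f_0$, written in the coordinates \eqref{coord}, define
\begin{gather*}
\|U\|=\|\nabla U\|_{H^3(P_n)}+\delta\|U\|_{L^2(P_n)},\\
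[F]=\sum_{\Omega}\|F\|_{L^2(\Omega)}+\sup_{k\ \mathrm{slow}}\varrho_k^{-1}\Big|\int_{P_n}(F_X,F_Z)\bar e_k\Big|.
\end{gather*}
Here $\Omega$ runs over a tiling of $P_n$ by cells of size comparable to one.

\begin{lem}\label{inverse}
Let $n\in\mathcal N$. Then $\ker J$ consists of the normal parts of conformal Killing fields. There is a linear map $\mathcal G$, commuting with $\iota$ and with translations in $y$, such that $\mathcal GF=\mathcal Rw$, where
$$Jw-\mathcal R^*F\in\ker J,\qquad\|\mathcal GF\|\lesssim n^{11/8}[F].$$
\end{lem}

\begin{proof}
We solve the equation in each mode. If $\eta_0$ is large, then $J$ is uniformly coercive on the modes with $|\eta|\geq\eta_0$. These contribute $O(\|F\|_{L^2})$ to $\|\mathcal GF\|$.

There are $O(n^2)$ other modes. For them, the components $G_k$ of $\mathcal R^*F$ satisfy
\begin{equation}\label{source}
\|G_k\|_{L^2(0,\ell)}\lesssim n^{-2}[F],\qquad|\langle G_k,\nu_i\rangle|\lesssim\varrho\, n^{-2}[F]\quad\text{if $k$ is slow}.
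\end{equation}
We will find numbers $m_k$ such that $\|\mathcal R(e_kw_k)\|\lesssim n^{-1}m_k[F]$.

\emph{Modes which are not slow.} By variation of constants, we can take $m_k=1+|(\mathcal M-\mu)^{-1}|$. If $|\eta|$ is much smaller than $\varrho_0$, then all eigenvalues of $\mathcal M$ are close to $1$ and $\mu$ is not, so $m_k\lesssim1$. Otherwise, \eqref{intertwine} makes $\mathcal M$ block triangular in a uniformly controlled basis. One block is $M^2$. By \eqref{hyperbolic}, the other has no eigenvalue near the unit circle. Since
$$2\sqrt\mu\,(M^2-\mu)^{-1}=(M-\sqrt\mu)^{-1}-(M+\sqrt\mu)^{-1},$$
we obtain
\begin{equation}\label{fast}
m_k\lesssim1+|E(|x|,\eta)|^{-1}+|E(2-|x|,\eta)|^{-1}.
\end{equation}

\emph{Slow modes.} At $(x,\eta,\delta)=0$, the periodic solutions are spanned by $\nu_1$ and $\nu_3$. Indeed, the rotation and the dilation of the $(X,Z)$-plane give the two other solutions, and no nonzero combination of those is periodic. So we can solve for $w_k^\perp$ and reduce the equation to a Hermitian $2\times2$ matrix $S(x,\eta,\delta)$, acting on $a_k$. The operator $e_k^{-1}Je_k$ is $O(\varrho)$ on $\nu_1$ and $\nu_3$. Hence \eqref{source} gives
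$$\varrho|a_k|+\|w_k^\perp\|_{H^4(0,\ell)}\lesssim(1+\varrho^2|S^{-1}|)\,n^{-2}[F],$$
and we can take $m_k=1+\varrho^2|S^{-1}|$.

The function $\det S$ differs from \eqref{factor} by a nonvanishing analytic factor, since both come from finite-dimensional reductions of the same analytic Fredholm family. By \eqref{Esize}, $E\neq0$ in the modes $(\pm2,0)$ and $(0,\pm2)$. So the last factor of \eqref{factor} vanishes in these modes for all large $n$. This determines the second order Taylor polynomial of $\Theta$:
\begin{equation}\label{Theta}
2\cos\pi x-\Theta=-\pi^2n^{-2}(l^2+j^2-4)+O(\varrho^3).
\end{equation}
Consequently, for some $c\neq0$,
\begin{equation}\label{quartic}
\det S=c\,n^{-4}(l^2-j^2)(l^2+j^2-4)+O(\varrho^5).
\end{equation}

We have $S(-x,-\eta,\delta)=\overline{S(x,\eta,\delta)}$, and $S(0,0,\delta)$ is even in $\delta$. So the linear part of $S$ is Hermitian and purely imaginary. Its determinant vanishes by \eqref{quartic}, and therefore it is zero. Thus $S=O(\varrho^2)$. Outside the modes \eqref{nine}, the factor \eqref{Theta} has size $\varrho^2$, and we get
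\begin{equation}\label{slow}
m_k\lesssim1+\varrho^2|E(|x|,\eta)|^{-1}.
\end{equation}

For the modes \eqref{nine}, write the quadratic part of $S$ as $n^{-2}S_2(l,j)$. We claim that $S_2\neq0$ in each of them. Except at $(0,0)$, this holds because $\det S_2$ has nonzero gradient there. If $S_2(0,0)=0$, then the part of $\det S_2$ of degree two in $(l,j)$ is the determinant of a purely imaginary Hermitian matrix, so it is nonpositive. But it changes sign by \eqref{quartic}. This proves the claim.

Hence in these modes $S$ has a one-dimensional kernel, and its other eigenvalue has size $n^{-2}$. Subtracting from $G_k$ its projection to $\ker J$ preserves \eqref{source}. We then solve with $a_k\perp\ker S$, and obtain $m_k\lesssim1$.

\emph{Summation.} Let $l'$ be $|l|$ or $2n-|l|$, and $m=l'-|j|$. By \eqref{Esize}, the terms involving $E$ in \eqref{fast} and \eqref{slow} are at most
$$C(l'+|j|)\,\big|m-n\,\omega(l'/n,n^{-2})\big|^{-1}.$$
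For $m\neq0$ we use \eqref{sum}. For $m=0$ we have $l'\geq2$, and \eqref{cubic} gives the bound $Cn^2/l'^2$. So $J$ is invertible outside the modes \eqref{nine}, and $n^{-2}\sum m_k^2\lesssim n^{11/4}$. The lemma follows by orthogonality.
\end{proof}

\section{Connected sums of Pinkall's tori}
In this section we first prove Theorem \ref{main2}, and then Theorem \ref{main1}. We fix $n\in\mathcal N$ and $\delta=\delta_n$.

\subsection{A family of connected sums}
The surface will consist of one central torus and $g-1$ copies of a second torus. It depends on data $(U_1,U_2,\lambda,\beta)$, with $U_i$ in the range of $\mathcal R$ and
\begin{equation}\label{ball}
\|U_i\|\leq\delta^{3/2},\qquad11\leq\lambda\leq13,\qquad|\beta|\leq\delta^{13/4}.
\end{equation}
Both $U_i$ are required to commute with $\iota$. In addition, $U_1$ is invariant under the Hopf rotation of order $g-1$. These conditions imply that $U_i=0$ on $\{s=0\}$. Since $|\nabla U_i|+\delta|U_i|\lesssim\delta^{3/2}$, the tori $f_0+U_i$ are embedded.

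For each torus take a stereographic chart which is centered, and isometric, at $o=f_0(0,0)$. Choose it so that $\iota(x_1,x_2,x_3)=(-x_1,x_2,-x_3)$ and the tangent plane at $o$ is $\{x_3=0\}$. In a fixed small ball $B_{r_0}$, the torus is the graph of a function $u_i$ which vanishes to first order at $0$. With suitable directions of the axes,
\begin{equation}\label{graph}
\|u_i-u_0\|_{H^4}\lesssim\delta^{3/2},\qquad u_0=\delta x_1x_2+\tfrac16x_1^3+O(\delta|x|^3+|x|^5).
\end{equation}
Here $u_0$ describes $P_n$, and its expansion may be differentiated.

Write $x=r(\cos v\cos\theta,\cos v\sin\theta,\sin v)$. This identifies $\R^3\setminus\{0\}$ conformally with $\R\times S^2$. The graph of $u_i$ becomes a graph $v=v_i(r,\theta)$, where $v_i=u_i/r$ to first order. Put
$$\rho=\sqrt\lambda\,\delta,\qquad r_1=\rho e^\tau,\qquad r_2=\rho e^{-\tau},\qquad V_i(\tau,\theta)=v_i(r_i,\theta).$$
In other words, the two charts are identified by the inversion in $\partial B_\rho$.

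Let $\chi(r)$ be a cutoff function equal to $1$ for $r\leq r_0/4$ and to $0$ for $r\geq r_0/2$. The neck is the graph of
$$V=\begin{cases}V_1+\chi(r_1)(V_2+\beta\tau\cos\theta),&\tau\geq0,\\
V_2+\chi(r_2)(V_1+\beta\tau\cos\theta),&\tau\leq0.\end{cases}$$
The two formulas agree near $\tau=0$. Using the Hopf rotation, we repeat this construction at the other points of the orbit of $o$ on the first torus. We get a closed $H^4$ surface $\Sigma$ of genus $g$. It is embedded, because the parts $\tau>0$ and $\tau<0$ are embedded and lie on different sides of $\partial B_\rho$.

For a graph in $\R\times S^2$, the quadratic part of $|A^\circ|^2d\mu$ is
$$\big(\tfrac12(V_{\tau\tau}-V_{\theta\theta}-V)^2+2V_{\tau\theta}^2\big)\,d\tau d\theta.$$
So the Euler--Lagrange operator is $\mathcal E(V)=L_0V+N_0(V)$, where $L_0v=r^3\Delta^2(rv)$. Its kernel contains $\tau\cos\theta$. The term $N_0$ is odd in $V$, and hence at least cubic. Define
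\begin{align*}
\mathcal F_1&=1_{\{\tau>0\}}\big(\mathcal E(V_1)+\chi(r_1)\mathcal E(V_2)-\mathcal E(V)\big),\\
\mathcal F_2&=1_{\{\tau<0\}}\big(\mathcal E(V_2)+\chi(r_2)\mathcal E(V_1)-\mathcal E(V)\big).
\end{align*}

Let $\mathbf E(U)$ be the Euler--Lagrange operator of $\int|A^\circ|^2d\mu$ at $f_0+U$. It is a scalar multiple of the unit conormal $\nu_U$. Near $o$,
$$\mathbf E(U_i)=b_i^{-1}\mathcal E(V_i)\,\nu_{U_i},\qquad|b_i|\asymp r_i^3.$$
Set $F_i=b_i^{-1}\mathcal F_i\,\nu_{U_i}$ near $o$, and extend it by symmetry and by zero.

\begin{lem}\label{error}
We have $[F_i]\lesssim\delta^3$. Moreover, $\mathbf N(U)=\mathbf E(U)-J(\nu\cdot U)\nu$ satisfies $[\mathbf N(U)]\lesssim\|U\|^2$ for small $\|U\|$.
\end{lem}

\begin{proof}
Consider an annulus $r\leq r_1\leq2r$ with $r\geq\rho$, and use the coordinates $(\tau,\theta)$. By \eqref{graph},
$$\|V_1\|_{H^4}\lesssim\delta r+r^2\lesssim r^2,\qquad
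\|V_2\|_{H^4}+\|\beta\tau\cos\theta\|_{H^4}\lesssim\delta^3/r.$$
Where $\chi=1$, the linear terms in $\mathcal F_1$ cancel. Thus
$$\|\mathcal F_1\|_{L^2}\lesssim r^4\cdot\delta^3/r+(\delta^3/r)^3\lesssim\delta^3r^3.$$
The same bound holds where $\chi$ varies, since $r\asymp1$ there. The corresponding part of $F_1$ has norm $O(\delta^3r)$ in $L^2(P_n)$. Summing over dyadic $r$ gives $\|F_1\|_{L^2}\lesssim\delta^3$.

The field $F_1$ is supported in $g-1$ discs of bounded radius. On each of them its $X$ and $Z$ components are odd in $s$, so they have mean zero. Hence $[F_1]\lesssim\delta^3$. The proof for $F_2$ is the same.

The ambient metric depends on the coordinates only through $\delta Z$. So the Lagrangian is a smooth function of $s$ and $(\delta U_Z,\nabla U,\nabla^2U)$, uniformly in $\delta$. It follows that
$$\mathbf N(U)=\partial_a\partial_bQ^{ab}+\partial_aQ^a+\delta Q,$$
where each $Q$ is at least quadratic in $(\delta U_Z,\nabla U,\nabla^2U)$. Since $H^2(\Omega)$ is an algebra, $\sum_\Omega\|Q\|_{H^2(\Omega)}\lesssim\|U\|^2$ for each of them. This bounds the first part of $[\mathbf N(U)]$. Integration by parts bounds the second.
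\end{proof}

\subsection{The fluxes through the neck}
Let $\zeta(\tau)$ be smooth, with $\zeta=0$ for $\tau\leq-1$ and $\zeta=1$ for $\tau\geq1$. For a conformal Killing field $\xi$, let $\Phi(\xi)$ be the first variation of $\int|A^\circ|^2d\mu$ on the neck under $\zeta\xi$. By conformal invariance, only the region $|\tau|\leq1$ contributes, and the first variation under $(1-\zeta)\xi$ is $-\Phi(\xi)$.

Let $D=\partial_\tau$ be the dilation, and $R$ the rotation about the $x_2$-axis.

\begin{lem}\label{flux}
There are constants $c_1,c_2\neq0$ such that
$$\Phi(D)=c_1\delta^4\lambda(\lambda-12)+O(\delta^{9/2}),\qquad\Phi(R)=c_2\beta+O(\delta^{7/2}).$$
\end{lem}

\begin{proof}
On $|\tau|\leq1$ we have $\|V\|_{C^2}\lesssim\delta^2$. By \eqref{graph}, $V=V^0+O(\delta^{5/2})$ in $H^2$, where
$$V^0=\delta\rho\cosh\tau\sin2\theta+\frac{\rho^2}{12}\cosh2\tau\,(\cos3\theta+3\cos\theta).$$
Note that $L_0V^0=0$. Up to cubic terms, $\Phi(D)$ is a quadratic form in the $2$-jet of $V$. On solutions of $L_0V=0$, this form is a nonzero multiple of the conserved Hamiltonian. A term $p(\tau)\cos j\theta$ or $p(\tau)\sin j\theta$ contributes
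$$p''^2-2p'p'''+2(j^2+1)p'^2-(j^2-1)^2p^2$$
to that Hamiltonian. Evaluating at $\tau=0$, we get for $V^0$
$$-8\delta^2\rho^2-\tfrac13\rho^4+\rho^4=\tfrac23\delta^4\lambda(\lambda-12).$$
This proves the first formula.

At $V=0$, the field $\zeta R$ changes $V$ by $\pm\zeta\cos\theta$. So $\Phi(R)$ is a linear function of $V$, up to $O(\delta^4)$. The term $\beta\tau\cos\theta$ contributes $\pm4\pi\beta$. We may replace $V_i$ by $u_i/r_i$, with another error $O(\delta^4)$. Integrating by parts, $u_1/r_1$ contributes
$$\pm\int(1-\zeta)\,x_1\Delta^2u_1\,dx=O\big(\delta^2\|\Delta^2u_1\|_{L^2(B_{C\delta})}\big).$$
This is $O(\delta^{7/2})$ by \eqref{graph}. The same argument applies to $u_2$.
\end{proof}

\subsection{The proof of Theorem \ref{main2}}
Consider the map
$$U_i\mapsto\mathcal G\big(F_i-\mathbf N(U_i)\big),\qquad
\lambda\mapsto\lambda-\frac{\Phi(D)}{c_1\delta^4\lambda},\qquad
\beta\mapsto\beta-\frac{\Phi(R)}{c_2}.$$
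It preserves the symmetries. By Lemmas \ref{inverse}, \ref{error} and \ref{flux}, the new data satisfy
$$\|U_i\|\lesssim\delta^{13/8},\qquad|\lambda-12|\lesssim\delta^{1/2},\qquad|\beta|\lesssim\delta^{7/2}.$$
So for large $n$ the convex, weakly compact set \eqref{ball} is mapped into itself.

The map is weakly continuous. Indeed, weak convergence in $H^4$ implies strong convergence in $W^{3,p}$ for every $p<\infty$, and all our operators are affine in the fourth derivatives. By the Schauder--Tychonoff theorem there is a fixed point.

At this point $\Phi(D)=\Phi(R)=0$. Write $\mathbf E(U_i)-F_i=e_i\nu_{U_i}$. Then $z_i=\mathcal R^*(e_i\nu_{U_i})$ belongs to $\ker J$. Since $\mathcal R^*(e_i\nu)=e_i$,
\begin{equation}\label{ez}
\|e_i-z_i\|_{L^2}\lesssim\delta^{3/2}\|e_i\|_{L^2}.
\end{equation}
By the definition of $\mathcal F_1$, we have $\mathcal E(V)=b_1e_1+\chi(r_1)b_2e_2$ for $\tau>0$, and similarly for $\tau<0$. It remains to prove that
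$$\varepsilon:=\|e_1\|_{L^2}+\|e_2\|_{L^2}=0.$$

Let $\xi$ be a conformal Killing field of the $i$-th sphere which has the symmetries of $U_i$ and satisfies $|\xi|\leq1$. Deform $\Sigma$ by $\xi$ on the $i$-th torus, and cut the deformation off in the necks of that torus. The first variation is $(g-1)\Phi(\xi)$ if $i=1$, and $-\Phi(\xi)$ if $i=2$.

We can also compute this variation from $e_1$ and $e_2$. In a neck, the variation of $V$ is $O(1/r_i)$, and it is supported where $r_{3-i}\lesssim r_i$. Since $|b_j|\asymp r_j^3$ and $d\tau d\theta\asymp r_j^{-2}dx$, the necks contribute $O(\varepsilon)$. Elsewhere, the normal part of $\xi$ is $\nu\cdot\xi+O(\delta^{3/2})$, and the area is $O(\delta^{-2})$. Therefore
\begin{equation}\label{balance}
k_i\Phi(\xi)=\int_{P_n}e_i\,\nu\cdot\xi+O(\varepsilon),\qquad k_1=g-1,\quad k_2=-1.
\end{equation}

In the $i$-th chart, the conformal Killing fields which commute with $\iota$ are spanned by $D$, $R$, and
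$$T_i=\partial_{x_2},\qquad K_i=2x_2\,x\cdot\nabla-|x|^2\partial_{x_2}.$$
The inversion gives $K_i=-\rho^2T_{3-i}$. The coefficients of $T_i$ and $K_i$ in $\xi$ are $\alpha=O(1)$ and $O(\delta^2)$, respectively. Putting $p=|\Phi(T_1)|+|\Phi(T_2)|$, we find
$$\Phi(\xi)=\alpha\,\Phi(T_i)+O(\delta^4p).$$

First take $\xi=\partial_Y$ on each sphere. Then $|\alpha|=1$ and $\nu\cdot\xi=0$, so \eqref{balance} gives $p\lesssim\varepsilon$. Consequently $\int e_i\,\nu\cdot\xi=O(\varepsilon)$ for every $\xi$ as above.

If $z_i\neq0$, then by Lemma \ref{inverse}, \eqref{Killing} and averaging over the symmetries, we can choose $\xi$ with $\nu\cdot\xi=cn\,z_i/\|z_i\|_{L^2}$, where $c>0$ is fixed. With \eqref{ez} this yields $n\varepsilon\lesssim\varepsilon$. Hence $\varepsilon=0$ for large $n$.

Thus $\Sigma$ solves \eqref{Willmore}, and it is smooth by elliptic regularity. We call it $\Sigma_{g,n}$.

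Since $P_n$ is critical, passing from $f_0$ to $f_0+U_i$ changes $\int|A^\circ|^2d\mu$ by $O(\|U_i\|^2)=O(\delta^3)$. By the bounds in the proof of Lemma \ref{error}, making the necks changes it by $O(\delta^3)$ as well. As $\chi(\Sigma)=2-2g$, we get the formula for $W(\Sigma_{g,n})$. \hfill$\Box$

\subsection{The proof of Theorem \ref{main1}}
We have $W(\Sigma_{g,n})=gd_0^2n^2+O(1)$. These numbers are distinct for large $n$. Since $\mathcal N$ has positive lower density, we get 1) and the lower bound $c_g\sqrt\Lambda$. Each neck is an essential annulus of modulus at least $c\log n$, which gives 2).

If an open piece of a surface is minimal for a conformal metric of constant curvature, then the five components of its conformal Gauss map are linearly dependent there \cite{Br}. For a Willmore surface they are then dependent everywhere, by analyticity. Up to constant factors, these components are $H$ and the entries of $\delta N+\frac12H\delta f$, where $f$ and $N$ are viewed in $\R^4$.

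On $P_n$, after complexification, these functions lie in the five different modes $(0,0)$ and $(\pm1,\pm1)$. They are bounded, and their $L^2$ norms are comparable to $n$. On the central torus of $\Sigma_{g,n}$, outside $g-1$ discs of bounded radius, they change by $o(1)$ uniformly. So they remain independent, and 3) follows. \hfill$\Box$

\section{Appendix}
Here we prove Lemma \ref{arith}. The notation is independent of the previous sections.

Huxley \cite{Hu} proved that a convex arc has $O(Q^{1+\epsilon})$ rational points of denominator at most $Q$ within distance $Q^{-2}$. This is just too weak for us, since it allows one such point for every denominator. For algebraic curves, better bounds at smaller distances are given in \cite{AM}. We need a shifted version for a transcendental curve. We will use the lattices attached to short arcs by Elkies \cite{E}, the averaging argument of Eskin, Margulis and Mozes \cite{EMM}, and the linearization idea of Dani and Margulis \cite{DM}.

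\subsection{Lattices along the curve}
Let $I=[1,3]$. For $M=1,2,4,\dots$, put
\begin{gather*}
\gamma(x)=M^3\omega_0(x/M),\qquad\Lambda=M^{-4/3}(\Z\times M\Z\times M^3\Z),\\
F(p)=p_1\big(p_3-p_1\gamma(p_2/p_1)\big).
\end{gather*}
The lattice $\Lambda$ is unimodular. The functions $\gamma$, together with their limit $cx^3$, form a compact analytic family near $I$. There $\gamma$, $\gamma''$ and $x\gamma'-\gamma$ are comparable to one. All constants below are independent of $M$.

A triple $(n,l,m)\in\Z^3$ with $Q\leq n\leq2Q$ and $Ml/n\in I$ corresponds to $p=M^{-4/3}(n,Ml,M^3m)\in\Lambda$. With $R=QM^{-4/3}$, we have
\begin{equation}\label{dictionary}
R\leq p_1\leq2R,\qquad p_2/p_1\in I,\qquad F(p)=M^{1/3}n\big(m-n\omega_0(l/n)\big).
\end{equation}
Divide $I$ into \emph{windows} of length $1/R$. We say that $p$ lies over the window containing $p_2/p_1$. Define a unimodular map and a quadratic form by
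\begin{gather*}
A_{x,R}\,p=\Big(\frac{p_1}R,\ p_2-xp_1,\ R\big(p_3-\gamma(x)p_1-\gamma'(x)(p_2-xp_1)\big)\Big),\\
q_x(a,b,c)=ac-\tfrac12\gamma''(x)b^2.
\end{gather*}
If $p_1\asymp R$ and $|p_2/p_1-x|\leq U/R$, then Taylor's formula gives
\begin{equation}\label{Taylor}
F(p)=q_x(A_{x,R}\,p)+O(U^3/R).
\end{equation}

For a unimodular lattice $\Gamma$, let $1/\alpha(\Gamma)$ be the least length of a nonzero vector in $\Gamma$ or in its dual. By Minkowski's theory of successive minima, any unit ball contains $O(\alpha(\Gamma))$ points of $\Gamma$. The function $\alpha(A_{x,R}\Lambda)$ varies by a bounded factor on each window.

\begin{lem}\label{average}
For $\epsilon>0$ and $R\geq M^{4/3}$,
$$\int_I\alpha(A_{x,R}\Lambda)\,dx\leq C_\epsilon R^\epsilon M^{1/3}.$$
\end{lem}

\begin{proof}
First let $R=M^{4/3}$. Suppose that $|A_{x,R}\,p|\leq cM^{-1/3}$, with $c$ small. Then $|p|\lesssim cM$, so $m=0$. The last two coordinates now give $|p_1|+|p_2|\lesssim cM^{-1/3}$, so $l=0$. The last coordinate then gives $|p_1|\lesssim cM^{-5/3}$, so $n=0$.

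A dual vector $\xi=(M^{4/3}n,M^{1/3}l,M^{-5/3}m)$ is transformed into
$$\big(R(\xi_1+x\xi_2+\gamma\xi_3),\ \xi_2+\gamma'\xi_3,\ \xi_3/R\big).$$
If this has length at most $cM^{-1/3}$, the same argument gives $n=0$, $l=0$, $m=0$ in turn. So $\alpha\lesssim M^{1/3}$ for this $R$.

Next fix a large $K$, and let $R\geq K^2$ and $0\leq s\leq1$. Up to a uniformly bounded unimodular factor on the left, $A_{x+s/R,KR}A_{x,R}^{-1}$ is
$$(a,b,c)\mapsto\big(a/K,\ b-sa,\ K(c-\gamma''sb+\tfrac12\gamma''s^2a)\big).$$
It sends a unit vector to one of length comparable to $K|P|+|P'|+|P''|/K$, where $P(s)$ is a quadratic polynomial of norm comparable to one. The reciprocal of this length has integral $O(\log K)$ over $[0,1]$. Indeed, if $|P''|$ is small, then $|P|+|P'|\gtrsim1$; otherwise the last two terms suffice. The dual action has the same form.

Let $v$ be a shortest vector of $\Gamma=A_{x,R}\Lambda$. If all lattice vectors independent of $v$ are longer than $CK^2|v|$, then the image of $v$ is a shortest vector for every $s$. Otherwise, a cross product gives a dual vector of length at most $CK^2|v|^2$, so $|v|^{-1}\lesssim K\alpha(\Gamma)^{1/2}$. The same alternative holds for the dual lattice. Hence
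$$\int_0^1\alpha(A_{x+s/R,KR}\Lambda)\,ds\leq C\alpha(\Gamma)\log K+C_K.$$
We sum over the windows and iterate, with $K$ so large that $C\log K\leq K^\epsilon/2$.
\end{proof}

Let $1\leq T\leq Q^{1/2}$. Consider the triples with $Q\leq n\leq2Q$, $0\leq l\leq3n$, $m\neq0$ and $|m-n\omega_0(l/n)|\leq T/Q$. They satisfy $l\gtrsim Q^{2/3}$. So only $M\lesssim Q^{1/3}$ can occur, and then $R\geq M^{4/3}$. Over each window, their images under $A_{x,R}$ lie in $O(M^{1/3}T)$ unit balls. By Lemma \ref{average}, the number of these triples for a given $M$ is
\begin{equation}\label{crude}
O\big(TQ^{1+\epsilon}M^{-2/3}\big).
\end{equation}

\subsection{Points very close to the shifted cone}
Fix $0<\eta<1/2$ and put $\mu=R^{-\eta}$. Let $\psi$ be a function on $I$ with bounded Lipschitz norm, and
$$\mathcal B=\{p\in\Lambda:\ R\leq p_1\leq2R,\ \ p_2/p_1\in I,\ \ |F(p)-\psi(p_2/p_1)|\leq\mu\}.$$
A window is \emph{occupied} if some point of $\mathcal B$ lies over it.

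\begin{lem}\label{windows}
There is $\theta>0$, depending on $\eta$, such that for $M\leq R^\theta$ at most $CR^{1-\theta}$ windows are occupied.
\end{lem}

\begin{proof}
Let $U$ be a small power of $R$, and assume $M\leq U^{1/100}$. The exponents $C$ below do not depend on this power. Group the windows into \emph{blocks} of length $U/R$. Call a block $B$, starting at $x$, \emph{rich} if it has at least $U^{9/10}$ occupied windows and $\alpha(A_{x,R/U}\Lambda)\leq U^{1/20}$. By Lemma \ref{average}, the other blocks contain $O(RU^{-1/30})$ occupied windows in all. So it suffices to bound the total length of the rich blocks by a negative power of $R$.

\emph{A rich block determines a rational conic.} Take a reduced basis of $A_{x,R/U}\Lambda$. The points of $\mathcal B$ over $B$ have integer coordinates $O(U^{21/20})$ in this basis. Let $\mathcal V$ be the space of polynomials of the type ``quadratic form plus constant'' which vanish at all these points.

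By \eqref{Taylor}, the polynomial $q_x\circ A_{x,R}-\psi(x)$ is $O(\mu)$ at the points. By Cramer's rule, it is within $O(\mu U^C)$ of some $P\in\mathcal V$. The quadratic part of $P$ has rank three, so $P$ is irreducible.

If $\dim\mathcal V\geq2$, the points lie on a curve of degree at most four. A line in this curve accounts for only $O(1)$ occupied windows, because $\gamma''\asymp1$. An irreducible curve of bounded degree, other than a line, has $O(H^{1/2+\epsilon})$ integer points in a box of side $H$ \cite{Pila}. We would get fewer than $U^{9/10}$ occupied windows. Hence $\dim\mathcal V=1$.

Thus the quadratic part $q_B$ of $P$ is proportional to an integral form, with coefficients $O(U^C)$ in the reduced basis, and
\begin{equation}\label{qB}
q_B\circ A_{x,R}^{-1}=q_x+O(\mu U^C).
\end{equation}
Put $h_B(t)=R^2q_B(1,t,\gamma(t))$. Then $|h_B|\lesssim\mu U^C$ on $B$.

\emph{A gap.} We claim that, for a large fixed $C_1$ and any rich block $B'$,
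\begin{equation}\label{gap}
|h_B|\leq U^{-C_1}\text{ on }B'\quad\Longrightarrow\quad|h_B|\lesssim\mu U^C\text{ on }B'.
\end{equation}
Let $B'$ start at $x'$, and put $q'=q_B\circ A_{x',R}^{-1}$. For $0\leq s\leq1$,
$$h_B(x'+s/R)=q'\big(1,\,s,\,\tfrac12\gamma''(x')s^2+O(1/R)\big).$$
It follows that $q'=tq_{x'}+O(U^{-C_1}+|q'|/R)$ for some real $t$. Since $|\det q'|\asymp1$ by \eqref{qB}, we have $|t|\asymp1$.

So $q_B$ is close to a multiple of $q_{B'}$. In the reduced basis of $B'$, both are proportional to integral forms with coefficients $O(U^C)$. The $2\times2$ minors of these two coefficient vectors are integers of size $O(U^C(U^{-C_1}+\mu))$. They vanish if $C_1$ is large and $U$ is a small enough power of $R$. Then $q_B$ is a bounded multiple of $q_{B'}$, which proves \eqref{gap}.

\emph{Conclusion.} Each $\gamma$ continues analytically to an inflection point at $0$, so its graph lies on no conic. Hence $1,t,t^2,\gamma,t\gamma,\gamma^2$ are linearly independent, and $\sup_I|h_B|\gtrsim R^2$. By compactness, the nonzero combinations of these six functions vanish to a uniformly bounded order. By \cite[Proposition 3.4]{KM}, there is $\kappa>0$ such that every such combination $h$ satisfies
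$$\big|\{t\in I':|h(t)|\leq\epsilon\sup\nolimits_{I'}|h|\}\big|\leq C\epsilon^\kappa|I'|$$
for all intervals $I'\subset I$.

Let $I_B$ be the largest interval containing $B$ on which $|h_B|\leq U^{-C_1}$. It is not all of $I$, so $\sup_{I_B}|h_B|=U^{-C_1}$. By \eqref{gap}, the rich blocks contained in $I_B$ have total length at most $C(\mu U^{C+C_1})^\kappa|I_B|$. At most two other blocks meet $I_B$. We may assume $U^{C+C_1}\leq\mu^{-1/2}$. Finally, choose a subfamily of the $I_B$ which covers the rich blocks with multiplicity at most two. This shows that their total length is $O(\mu^{\kappa/2})$.
\end{proof}

\begin{lem}\label{lines}
There is $\sigma>0$, depending on $\eta$, with the following property. If $M\leq R^\sigma$, then all but $O(R^{1-\sigma})$ points of $\mathcal B$ lie on exceptional lines, at most two for each occupied window. For the window at $x$, such a line has a primitive direction $v\in\Lambda$ with
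$$A_{x,R}\,v=a\,(1,O(1),O(1)),\qquad0<a\leq R^{-\sigma}.$$
It meets $\{p_1=0\}$ at a point $p$ with $|A_{x,R}\,p|\lesssim1$. If $\psi=0$, it passes through the origin.
\end{lem}

\begin{proof}
Put $\sigma_0=\min(\theta/4,\eta/5)$ and $\sigma=\sigma_0/4$. Over one window, we work in the lattice $\Gamma=A_{x,R}\Lambda$. Let $\lambda_1\leq\lambda_2$ be its first two successive minima. The points of $\mathcal B$ become bounded points $z$, with first coordinate in $[1,2]$ and $|q_x(z)-\psi(x)|\lesssim\mu$.

If $\lambda_1\geq R^{-\sigma_0}$, there are $O(R^{3\sigma_0})$ such points. By Lemma \ref{windows}, these windows contribute $O(R^{1-\sigma_0})$ in all.

If $\lambda_2\leq R^{-\sigma_0}$, slice $\Gamma$ by planes parallel to two independent short vectors. On every plane, the quadratic part of $q_x$ has norm at least $c$. So the set $\{|q_x-\psi(x)|\lesssim R^{-\sigma_0}\}$ has area $O(R^{-\sigma_0/2})$ in a bounded disc of that plane. This set contains a fundamental parallelogram around each of our points. Hence their number is $O(R^{-\sigma_0/2}\alpha(\Gamma))$.

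If $\lambda_1<R^{-\sigma_0}<\lambda_2$, slice $\Gamma$ by lines parallel to a shortest vector, and let $e$ be their unit direction. Call the line through one of our points $z$ \emph{exceptional} if
$$|q_x(e)|+|q_x(z,e)|\leq\mu^{1/2},$$
where $q_x(\cdot,\cdot)$ is the polar form. On any other line, our points lie in two segments of length $O(\mu^{1/4})$. So those lines carry $O(R^{-\sigma_0}\alpha(\Gamma))$ of them. By Lemma \ref{average}, the last two bounds sum over all windows to $O(R^{1-\sigma})$.

Consider an exceptional line. If the first coordinate of $e$ were small, then $e$ would be close to $\pm(0,0,1)$, since $q_x(e)$ is small. Then $q_x(z,e)$ would not be small. So the first coordinate of $e$ has size one, and the line contains a bounded point $(0,b,c)$. This point satisfies
$$-\tfrac12\gamma''(x)b^2=\psi(x)+O(\mu^{1/2}),\qquad q_x((0,b,c),e)=O(\mu^{1/2}).$$
These equations place it within $O(\mu^{1/4})$ of one of two fixed points. Both are the origin if $\psi=0$. Distinct lattice lines with direction $e$ are at least $\lambda_2/2$ apart, which is much larger than $\mu^{1/4}$. The lemma follows.
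\end{proof}

We will use the following consequence. For each $\sigma>0$ there is $\sigma'>0$ such that the number of primitive triples $(q,l,m)$ with
\begin{equation}\label{primitive}
T\leq q\leq2T,\quad0<l\leq3q,\quad m\neq0,\quad|m-q\omega_0(l/q)|\leq T^{-1-\sigma}
\end{equation}
is $O(T^{1-\sigma'})$. When $M$ exceeds a small power of $T$, this follows from \eqref{crude}. For the other $M$, apply Lemmas \ref{windows} and \ref{lines} with $\psi=0$, and note that a line through the origin contains only one such triple.

\subsection{The proof of Lemma \ref{arith}}
Let $Q$ be large. For triples with $Q\leq n\leq2Q$, $0\leq l\leq2n$ and $m\neq0$, put
$$\Delta=|m-n\,\omega(l/n,n^{-2})|.$$
Since $n\omega=n\omega_0+O(1/Q)$, estimate \eqref{crude} shows that $O(Q^{9/8+\epsilon})$ triples have $\Delta\leq Q^{-7/8}$. Hence all but $o(Q)$ values of $n$ occur in at most $Q^{1/4}$ of these triples.

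Call a triple \emph{resonant} if $\Delta\leq Q^{-5/4}$. If one of the above values of $n$ occurs in no resonant triple, then the left side of \eqref{sum} is at most
$$Q^{1/4}Q^{5/2}+CQ\cdot Q^{7/4}\lesssim Q^{11/4}.$$
So it is enough to find $cQ$ values of $n$ which occur in no resonant triple.

Apply Lemma \ref{lines} with $\eta=1/5$ and $\psi(x)=M^{1/3}\partial_\epsilon\omega(x/M,0)$. The Lipschitz norm of $\psi$ is bounded because $\omega$ is odd. By \eqref{dictionary}, the resonant triples with $M\leq R^\sigma$ belong to $\mathcal B$. By \eqref{crude}, there are $o(Q)$ resonant triples with $M>R^\sigma$. Thus all but $o(Q)$ resonant triples lie on exceptional lines.

Let $(q,l,m)$ be the primitive triple corresponding to the direction $v$ of such a line. Then $q=aQ$, $m\neq0$, $v_2/v_1=x+O(1/R)$ and $F(v)=O(a^2)$. So the triple satisfies \eqref{primitive}, with $T\leq q\leq2T$. It arises from $O(1)$ values of $M$ and $O(1)$ windows, and each of its lines contains $O(Q/q)$ of our triples. Summing over dyadic $T$, the lines with $q>q_0$ contain $O(Qq_0^{-\sigma'})$ triples.

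Now fix $q_0$ and let $q\leq q_0$. Only finitely many $v$ and $M$ can occur. Since $F(v)=O(Q^{-2})$, for large $Q$ we have
$$m/q=\omega_0(l/q),\qquad0<l/q\leq2.$$
The line meets $\{p_1=0\}$ at a bounded point of $q^{-1}\Lambda$, for which $p_3-\gamma'(v_2/v_1)p_2=O(1/R)$. This point also ranges over a finite set, so $p_3=\gamma'(v_2/v_1)p_2$ for large $Q$. By assumption 2), the slope is irrational, and therefore $p_2=p_3=0$. So the line passes through the origin, and $q$ divides every $n$ on it. By assumption 3), $q\geq2$.

By Mertens' theorem, for large $Q$ at least $cQ/\log q_0$ integers in $[Q,2Q]$ have no prime factor up to $q_0$. At most $CQq_0^{-\sigma'}+o(Q)$ of them occur in a resonant triple. Taking $q_0$ large, we complete the proof. \hfill$\Box$

\end{document}
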